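\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{amsmath, amsthm, amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem{conventions}[equation]{Conventions}

\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Sparse Lipschitz Functions and Metric Dimension Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Johnson and Lindenstrauss asked for the least $N$ such that every metric space with $n$ points
embeds with distortion $\alpha$ in some normed space of dimension $N$. For fixed $\alpha$, the best
known exponent of $n$ comes from a theorem of Matou\v sek from 1996, which gives distortion $2k-1$
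in dimension about $n^{1/k}$. We show that for all $k\ge2$ and $0<\theta\le1$, distortion
$2k-2+\theta$ is possible in dimension $O(k\theta^{-4/k}n^{1/k}(\ln n)^{1+2/k})$. This lowers the
exponent from $1/(k-1)$ to $1/k$ whenever $2k-2<\alpha<2k-1$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A metric space $(M,d)$ {\it embeds with distortion $\alpha$} in a normed space $X$ if there
is a map $F\colon M\to X$ such that
$$d(x,y)/\alpha\le\|F(x)-F(y)\|\le d(x,y)$$
for all $x,y\in M$. We denote by $D_n(\alpha)$ the least $N$ such that every metric
space with $n$ points embeds with distortion $\alpha$ in a normed space of dimension at most $N$.
Here the normed space is allowed to depend on the metric space. If we require that a single
normed space serve for all metric spaces with $n$ points, we obtain a second
number, which we denote by $U_n(\alpha)$. Thus $D_n(\alpha)\le U_n(\alpha)$.

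The problem of estimating $D_n(\alpha)$ was raised by Johnson and Lindenstrauss in \cite{JL}.
Bourgain showed in \cite{bourgain} that for fixed $\alpha$, it grows faster than $\ln n$.
An upper bound with exponent of order $1/\alpha$ was found by Johnson, Lindenstrauss
and Schechtman in \cite{JLS}, and Arias-de-Reyna and Rodr\'\i guez-Piazza proved in \cite{AR} that
$D_n(\alpha)$ is linear in $n$ when $\alpha<2$. In \cite{mat}, Matou\v sek proved that
$D_n(\alpha)\ge c(\alpha)n^{1/(2\alpha)}$ for some $c(\alpha)>0$ and that
\begin{equation}\label{old}
U_n(\alpha)\le12\alpha\, n^{1/\lfloor(\alpha+1)/2\rfloor}\ln n.
\end{equation}
A polynomial lower bound for expanders was later given by Naor in \cite{gap}, and
superlogarithmic distortion was treated by Altschuler and Tikhomirov in \cite{AT}.
We refer to \cite{icm} for the history of the subject.

The embeddings behind \eqref{old} take their values in $\ell_\infty$. Using the incidence graphs of
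generalized polygons, Matou\v sek showed that the exponent in \eqref{old} is optimal for $U_n(\alpha)$
when $\alpha<7$ and when $9\le\alpha<11$. As far as we know, no smaller exponent has appeared in
the literature for $D_n(\alpha)$ for any fixed value of $\alpha$.

In this paper, we use the freedom to choose the norm to obtain one. There are two theorems.
The first (see \ref{sk4}) concerns the functions $x\mapsto\max\{0,t-d(u,x)\}$,
which we call {\it cones}. It says that any $n^2$ cones, each supported well inside a ball with at
most $m$ points, can be approximated in the Lipschitz seminorm from a single space of functions
of dimension $O(m\ln^3n)$. This space depends on $M$.

The second (see \ref{main}) says that
$$D_n(2k-2+\theta)\le Ck\,\theta^{-4/k}n^{1/k}(\ln n)^{1+2/k}$$
for all integers $k\ge2$ and all $\theta\in(0,1]$. Thus for $D_n(\alpha)$, the exponent
$1/\lfloor(\alpha+1)/2\rfloor$ can be replaced by $1/\lceil\alpha/2\rceil$. This is an improvement
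on each of the intervals $2k-2<\alpha<2k-1$. It follows (see \ref{sep}) that $D_n(\alpha)$ is smaller
than $U_n(\alpha)$ by a power of $n$ on the intervals $(2,3)$, $(4,5)$, $(6,7)$ and $(10,11)$.
These results fall short of determining the exponent of $D_n(\alpha)$ for general $\alpha$;
see \ref{open}.

In the proof, the pairs of points are divided into two classes. If the balls of a suitable radius
about $u$ and $v$ are both small, we separate $u$ from $v$ by the difference of two cones.
If one of them is large, then Matou\v sek's argument with distances to random sets can be started
from this ball rather than from a single point. It then ends one step earlier.

\medskip
\centerline{$*\qquad*\qquad*$}

\begin{conventions}\label{conv}
Throughout, $(M,d)$ is a metric space with $n\ge2$ points. Vector spaces and functions are real.
The letter $C$ denotes an absolute constant, not necessarily the same at each occurrence. We set
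$$B(u,t)=\{x\in M\mid d(u,x)<t\}\quad\text{and}\quad\bar B(u,t)=\{x\in M\mid d(u,x)\le t\}$$
for all $u\in M$ and all $t\ge0$.
\end{conventions}

\section{Lipschitz functions}\label{lip}

In this section we restate the embedding problem in terms of spaces of functions and
record the two classical results that the proof requires.

\begin{notation}\label{li1}
For each function $f$ on $M$, let
$$\Lip(f)=\max_{x\ne y}\frac{|f(x)-f(y)|}{d(x,y)}.$$
This is a seminorm which vanishes precisely on the constant functions.
\end{notation}

\begin{definition}\label{li2}
Let $u,v$ be distinct points of $M$ and let $\alpha\ge1$. A vector space $E$ of functions on $M$
{\it $\alpha$-separates} $u$ and $v$ if it contains a function $f$ such that $\Lip(f)\le1$ and
$|f(u)-f(v)|\ge d(u,v)/\alpha$.
\end{definition}

The following observation is standard.

\begin{proposition}\label{li3}
Suppose that $E$ $\alpha$-separates every two distinct points of $M$. Then $M$ embeds with
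distortion $\alpha$ in a normed space of dimension at most $\dim E$.
\end{proposition}

\begin{proof}
Choose $o\in M$ and let $E_0=\{f-f(o)\mid f\in E\}$. Then $\Lip$ is a norm on $E_0$ and
$\dim E_0\le\dim E$. Let $X$ be the dual of $E_0$ and for each $x\in M$, let $F(x)\in X$ be
evaluation at $x$. Then $\|F(u)-F(v)\|$ is the supremum of $|f(u)-f(v)|$ over all $f\in E$ such
that $\Lip(f)\le1$. This number lies between $d(u,v)/\alpha$ and $d(u,v)$.
\end{proof}

\begin{definition}\label{li4}
For $u\in M$ and $t>0$, the {\it cone} $h_{u,t}$ is the function given by
$$h_{u,t}(x)=\max\{0,\ t-d(u,x)\}$$
for all $x\in M$. It vanishes outside $B(u,t)$ and $\Lip(h_{u,t})\le1$.
\end{definition}

\begin{proposition}\label{li5}
Suppose that $0<2t\le d(u,v)$ and let $h=h_{u,t}-h_{v,t}$. Then $\Lip(h)\le1$ and $h(u)-h(v)=2t$.
\end{proposition}

\begin{proof}
The balls $B(u,t)$ and $B(v,t)$ are disjoint, so $h(u)=t$ and $h(v)=-t$. Let $x,y\in M$.
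If one of the two balls contains neither $x$ nor $y$, then $|h(x)-h(y)|\le d(x,y)$ by \ref{li4}.
We can thus assume that $x\in B(u,t)$ and $y\in B(v,t)$. Then
$$|h(x)-h(y)|=2t-d(u,x)-d(v,y)\le d(u,v)-d(u,x)-d(v,y)\le d(x,y).\qedhere$$
\end{proof}

The next result is John's theorem \cite{john}.

\begin{theorem}\label{john}
Let $(V,\|\cdot\|)$ be a normed space of finite dimension $s$. Then there is an inner product on $V$
whose norm $|\cdot|$ satisfies $\|f\|\le|f|\le\sqrt s\,\|f\|$ for all $f\in V$.
\end{theorem}

We will also need the Johnson--Lindenstrauss lemma \cite{JL}.

\begin{theorem}\label{jl}
Let $Z$ be a finite subset of a Euclidean space $H$ and let $0<\eta\le1/2$. Then there exist
$N\le C\eta^{-2}\ln(|Z|+2)$ and a linear map $T\colon H\to{\mathbb R}^N$ such that
$\big||Tz|^2-|z|^2\big|\le\eta|z|^2$ for all $z\in Z$.
\end{theorem}

\begin{corollary}\label{jl2}
Let $Y$ be a finite subset of a Euclidean space $H$ and let $0<\eta\le1/2$. Then there exist
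$N\le C\eta^{-2}\ln(|Y|+2)$ and a linear map $T\colon H\to{\mathbb R}^N$ such that
$$|\langle Ta,Tb\rangle-\langle a,b\rangle|\le\eta\,|a|\,|b|$$
for all $a,b\in Y$.
\end{corollary}

\begin{proof}
We can assume that $Y$ consists of unit vectors. We apply \ref{jl} to the set
$Z=\{a\pm b\mid a,b\in Y\}$. By polarization, the left-hand side is at most
$\eta(|a+b|^2+|a-b|^2)/4=\eta$.
\end{proof}

\section{A partition of unity}\label{part}

The purpose of this section is to cut cones into Lipschitz pieces whose supports belong to one
fixed family of sets with small overlap. The result is \ref{pa7}.

\begin{notation}\label{pa1}
Let $m$ be an integer such that $0\le m\le n-1$. For each $x\in M$, we denote by $r(x)$ the
least $t\ge0$ such that $|\bar B(x,t)|\ge m+1$. Thus
$$|B(x,r(x))|\le m<|\bar B(x,r(x))|.$$
If $m=0$, then $r$ is identically zero. Otherwise $r$ is everywhere positive.
\end{notation}

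\begin{proposition}\label{pa2}
$\Lip(r)\le1$.
\end{proposition}

\begin{proof}
Let $x,y\in M$. The ball $\bar B(y,r(x)+d(x,y))$ contains $\bar B(x,r(x))$. Hence
$r(y)\le r(x)+d(x,y)$.
\end{proof}

From now until the end of Section~\ref{sketch}, we assume that $m\ge1$, we fix a number
$\varepsilon$ such that $0<\varepsilon\le1/8$ and we set
$$\lambda=\log_2(n^2+n).$$

\begin{definition}\label{pa3}
Let $x_1,\ldots,x_n$ be an enumeration of $M$ and let $x\in M$. An index $i$ is a {\it record}
for $x$ if $d(x,x_i)<d(x,x_j)$ for all $j<i$.
\end{definition}

The next lemma is the familiar bound on the length of the least-element lists of Cohen \cite{cohen}.
Random enumerations were used to partition metric spaces in \cite{CKR}, and partitions of
unity were derived from random partitions in \cite{LN}.

\begin{lemma}\label{pa4}
There is an enumeration of $M$ in which every point has at most $\lambda$ records.
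\end{lemma}

\begin{proof}
Choose the enumeration uniformly at random and let $R(x)$ be the number of records for $x$.
Fix $x$ and order $M$ linearly by distance from $x$, breaking ties in some fixed way. If $i$ is a
record for $x$, then $x_i$ is the least of $x_1,\ldots,x_i$ in this order. This latter event has
probability $1/i$, whatever the relative order of $x_1,\ldots,x_{i-1}$. The expectation of $2^{R(x)}$
is therefore at most
$$\prod_{i=1}^n(1+1/i)=n+1.$$
Hence $\sum_{x\in M}2^{R(x)}\le n(n+1)$ for at least one enumeration.
\end{proof}

\begin{notation}\label{pa5}
We fix an enumeration as in \ref{pa4}. Let $\psi_0=\varepsilon r$ and for $1\le i\le n$, let
$$\psi_i(x)=\min\{\psi_{i-1}(x),\ d(x,x_i)\}$$
for all $x\in M$. Let $\varphi_i=\psi_{i-1}-\psi_i$ and let $K_i=\{x\in M\mid\varphi_i(x)\ne0\}$.
\end{notation}

\begin{proposition}\label{pa6}
The following hold:
\begin{enumerate}[\rm(i)]
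\item $\varphi_i\ge0$ for all $i$ and $\varphi_1+\cdots+\varphi_n=\varepsilon r$.
\item $\Lip(\varphi_i)\le2$ for all $i$.
\item Each point of $M$ lies in $K_i$ for at most $\lambda$ values of $i$.
\item If $x\in K_i$, then $K_i\subset B(x,3\varepsilon r(x))$. In particular, $K_i\ne M$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\psi_0\ge\psi_1\ge\cdots\ge\psi_n=0$. Thus (i) holds. By \ref{pa2}, each $\psi_i$ is a
minimum of functions with Lipschitz constant at most~$1$. Thus (ii) holds.

Let $x\in K_i$. Then $d(x,x_i)<\psi_{i-1}(x)$. Hence $i$ is a record for $x$ and
$d(x,x_i)<\varepsilon r(x)$. By \ref{pa4}, it follows that (iii) holds. If also $y\in K_i$, then
$$d(x,y)<\varepsilon r(x)+\varepsilon r(y)\le2\varepsilon r(x)+\varepsilon d(x,y)$$
by \ref{pa2} and therefore $d(x,y)<3\varepsilon r(x)$. Since $3\varepsilon<1$, we conclude that
$|K_i|\le m<n$. Thus (iv) holds.
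\end{proof}

\begin{definition}\label{sparse}
A cone $h_{u,t}$ is {\it sparse} if $t\le(1-6\varepsilon)r(u)$.
\end{definition}

\begin{proposition}\label{pa7}
Let $h=h_{u,t}$ be a sparse cone, let $h_i=\varphi_ih/(\varepsilon r)$ for $1\le i\le n$ and let
$I=\{i\mid h_i\ne0\}$. Then the following hold:
\begin{enumerate}[\rm(i)]
\item $h=h_1+\cdots+h_n$ and $h_i$ vanishes outside $K_i$ for all $i$.
\item $\Lip(h_i)\le3/\varepsilon$ for all $i$.
\item $\sum_{i\in I}|K_i|\le\lambda m$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first assertion holds by \ref{pa6}(i).

Let $g=h/r$. By \ref{pa2}, $t-d(u,x)\le r(u)-d(u,x)\le r(x)$ for all $x\in M$. Hence
$0\le g\le1$. Let $x,y\in M$. Then
$$r(x)\big(g(x)-g(y)\big)=h(x)-h(y)+g(y)\big(r(y)-r(x)\big),$$
so $r(x)|g(x)-g(y)|\le2d(x,y)$. By \ref{pa6}(i), $\varphi_i(x)\le\varepsilon r(x)$.
By \ref{pa6}(ii), therefore,
\begin{align*}
|\varphi_i(x)g(x)-\varphi_i(y)g(y)|
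&\le\varphi_i(x)|g(x)-g(y)|+g(y)|\varphi_i(x)-\varphi_i(y)|\\
&\le(2\varepsilon+2)d(x,y).
\end{align*}
Since $h_i=\varphi_ig/\varepsilon$, it follows that (ii) holds.

Now let $i\in I$. Then $K_i$ contains a point $x$ such that $d(u,x)<(1-6\varepsilon)r(u)$.
By \ref{pa2}, $r(x)\le2r(u)$. By \ref{pa6}(iv), we thus have
$$K_i\subset B(x,6\varepsilon r(u))\subset B(u,r(u)).$$
The ball on the right has at most $m$ points. Hence (iii) holds by \ref{pa6}(iii).
\end{proof}

\section{Sparse cones}\label{sketch}

In this section we prove our first theorem. We write the values of the sparse cones as inner
products of short vectors and then apply \ref{jl2}. Random projection is a standard way to lower
the rank of a matrix of inner products. What matters here is that the error is small in the Lipschitz
seminorm, however small the distances in $M$ may be. We keep the notation of the previous section.

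\begin{notation}\label{sk1}
For $1\le i\le n$, let $V_i$ be the space of functions on $M$ that vanish outside $K_i$.
Thus $\dim V_i=|K_i|$ and by \ref{pa6}(iv), $\Lip$ is a norm on $V_i$. By \ref{john}, we can endow
$V_i$ with an inner product whose norm satisfies
\begin{equation}\label{sk1a}
\Lip(f)\le|f|\le\sqrt{|K_i|}\,\Lip(f)
\end{equation}
for all $f\in V_i$. Let $H$ be the external orthogonal direct sum of $V_1,\ldots,V_n$.
For each $x\in M$, let $e_x$ be the element of $H$ such that
$$\langle(f_1,\ldots,f_n),e_x\rangle=f_1(x)+\cdots+f_n(x)$$
for all $(f_1,\ldots,f_n)\in H$. For each sparse cone $h$, let $a_h=(h_1,\ldots,h_n)\in H$, where
$h_1,\ldots,h_n$ are as in \ref{pa7}.
\end{notation}

\begin{proposition}\label{sk2}
Let $h$ be a sparse cone and let $x,y\in M$. Then the following hold:
\begin{enumerate}[\rm(i)]
\item $h(x)=\langle a_h,e_x\rangle$.
\item $|a_h|\le3\sqrt{\lambda m}/\varepsilon$.
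\item $|e_x-e_y|\le\sqrt{2\lambda}\,d(x,y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assertion (i) holds by \ref{pa7}(i). By \eqref{sk1a} and \ref{pa7}(ii)--(iii), we have
$$|a_h|^2\le\sum_{i\in I}|K_i|\Lip(h_i)^2\le9\lambda m/\varepsilon^2.$$
Thus (ii) holds. Let $J$ be the set of indices $i$ such that $K_i$ contains $x$ or $y$.
By \ref{pa6}(iii), $|J|\le2\lambda$. Let $f=(f_1,\ldots,f_n)\in H$. By \eqref{sk1a} and the
Cauchy--Schwarz inequality,
$$|\langle f,e_x-e_y\rangle|\le\sum_{i\in J}|f_i(x)-f_i(y)|
\le d(x,y)\sum_{i\in J}|f_i|\le\sqrt{2\lambda}\,d(x,y)\,|f|.$$
Thus (iii) holds.
\end{proof}

\begin{theorem}\label{sk4}
Let ${\mathcal S}$ be a set of at most $n^2$ sparse cones. Then there is a vector space $E$ of
functions on $M$ such that
$$\dim E\le C\varepsilon^{-4}m\ln^3n$$
and for each $h\in{\mathcal S}$, there exists $\tilde h\in E$ with $\Lip(\tilde h-h)\le\varepsilon$.
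\end{theorem}

\begin{proof}
Let
$$Y=\{a_h\mid h\in{\mathcal S}\}\cup\{e_x-e_y\mid x,y\in M\}$$
and let $\eta=\varepsilon^2/(5\lambda\sqrt m)$. Let $T\colon H\to{\mathbb R}^N$ be as in \ref{jl2}.
Since $|Y|\le2n^2$ and $\lambda\le5\ln n$, we have $N\le C\varepsilon^{-4}m\ln^3n$.
Let $E$ be the space of all functions $x\mapsto\langle w,Te_x\rangle$ with $w\in{\mathbb R}^N$.
Then $\dim E\le N$.

Let $h\in{\mathcal S}$ and let $\tilde h(x)=\langle Ta_h,Te_x\rangle$ for all $x\in M$. Then
$\tilde h\in E$. By \ref{jl2} and \ref{sk2},
\begin{align*}
|(\tilde h-h)(x)-(\tilde h-h)(y)|
&=|\langle Ta_h,T(e_x-e_y)\rangle-\langle a_h,e_x-e_y\rangle|\\
&\le\eta\cdot\frac{3\sqrt{\lambda m}}{\varepsilon}\cdot\sqrt{2\lambda}\,d(x,y)
\le\varepsilon\,d(x,y)
\end{align*}
for all $x,y\in M$.
\end{proof}

\section{Distances to random sets}\label{rand}

We turn now to the pairs of points that cannot be treated with sparse cones. In this
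section, $m$ and $r$ are as in \ref{pa1}, with $m=0$ allowed. The proof of the following result is
the argument in \cite{mat}, which in turn builds on \cite{bourgain}. The only change is that the first
ball in the chain has positive radius and at least $m+1$ points.

\begin{proposition}\label{ra1}
Let $k\ge2$ be an integer and let $\Delta\ge1$ be a real number such that $(m+1)\Delta^{k-1}\ge n$.
Then there is a vector space $E'$ of functions on $M$ of dimension at most
$(k-1)\lceil16\Delta\ln n\rceil$ which $(2k-2)$-separates every two distinct points $u,v$ such that
\begin{equation}\label{ra1a}
\min\{r(u),r(v)\}\le\frac{d(u,v)}{4k-4}.
\end{equation}
\end{proposition}

\begin{proof}
Let $s=m+1$ and $q=\lceil16\Delta\ln n\rceil$. For each non-empty subset $A$ of $M$, let $f_A(x)$
be the distance from $x$ to $A$, and let $f_\emptyset=0$. Thus $\Lip(f_A)\le1$ for all $A$.
For $1\le i\le k-1$ and $1\le j\le q$, let $A_{ij}$ be a random subset of $M$ which contains each
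point with probability
$$p_i=\frac1{2s\Delta^i},$$
all choices being independent. Let $E'$ be the span of the functions $f_{A_{ij}}$.

Let $u,v$ be distinct points satisfying \eqref{ra1a} and let $\delta=d(u,v)/(2k-2)$. We can assume
that $r(u)\le\delta/2$. For $1\le i\le k$, let $w_i=u$ if $i$ is odd, let $w_i=v$ if $i$ is even
and let
$$B_i=B\big(w_i,(i-\tfrac12)\delta\big)\quad\text{and}\quad
\bar B_i=\bar B\big(w_i,(i-\tfrac12)\delta\big).$$
We have $|B_k|\le n\le s\Delta^{k-1}$. There is thus a least index $i$ such that $1\le i\le k-1$ and
\begin{equation}\label{ra1b}
|B_{i+1}|\le s\Delta^i.
\end{equation}
For this index, we also have
\begin{equation}\label{ra1c}
|\bar B_i|\ge s\Delta^{i-1}.
\end{equation}
Indeed, this follows from $r(u)\le\delta/2$ if $i=1$ and from the minimality of $i$ otherwise.
The radii of $\bar B_i$ and $B_{i+1}$ add up to $2i\delta\le d(u,v)$ and the second of these balls
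is open. Hence they are disjoint.

Let $A=A_{ij}$ for some $j$. By \eqref{ra1b}, $A$ misses $B_{i+1}$ with probability at least $1/2$.
By \eqref{ra1c}, $A$ meets $\bar B_i$ with probability at least
$1-e^{-1/(2\Delta)}\ge1/(4\Delta)$. These two events are independent. If they both occur, then
$f_A(w_i)\le(i-\frac12)\delta$ and $f_A(w_{i+1})\ge(i+\frac12)\delta$, so
$|f_A(u)-f_A(v)|\ge\delta$. The probability that $E'$ does not $(2k-2)$-separate $u$ and $v$ is
therefore at most
$$\big(1-1/(8\Delta)\big)^q\le e^{-q/(8\Delta)}\le n^{-2}.$$
Since there are fewer than $n^2$ pairs, some choice of the sets $A_{ij}$ succeeds for all of them.
\end{proof}

\section{The embedding theorem}\label{emb}

We can now put the two spaces of functions together.

\begin{theorem}\label{main}
Let $k\ge2$ be an integer and let $0<\theta\le1$. Every metric space with $n\ge2$ points embeds
with distortion $2k-2+\theta$ in a normed space of dimension at most
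$$Ck\,\theta^{-4/k}\,n^{1/k}(\ln n)^{1+2/k}.$$
\end{theorem}

\begin{proof}
We set
$$\beta=2k-2,\quad\varepsilon=\frac{\theta}{12\beta^2},\quad\Lambda=\varepsilon^{-4}\ln^2n,
\quad\Delta=(n\Lambda)^{1/k}\quad\text{and}\quad m=\lfloor\Delta/\Lambda\rfloor.$$
Then $\varepsilon\le1/48$, $\Lambda>1$ and $\Delta>1$. We have $\Delta/\Lambda<n^{1/k}<n$, so
$0\le m\le n-1$, and
$$(m+1)\Delta^{k-1}\ge\Delta^k/\Lambda=n.$$
Let $r$ be as in \ref{pa1} and let $E'$ be as in \ref{ra1}.

Let ${\mathcal P}$ be the set of $2$-element subsets $\{u,v\}$ of $M$ that do not satisfy
\eqref{ra1a}. For each $\{u,v\}\in{\mathcal P}$, let
$$t_{uv}=(1-6\varepsilon)\frac{d(u,v)}{2\beta}.$$
If $m=0$, then ${\mathcal P}$ is empty and we set $E=0$. Suppose that $m\ge1$.
For each $\{u,v\}\in{\mathcal P}$, both $r(u)$ and $r(v)$ exceed $d(u,v)/(2\beta)$, so the cones
$h_{u,t_{uv}}$ and $h_{v,t_{uv}}$ are sparse. Let ${\mathcal S}$ be the set of all these cones.
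Then $|{\mathcal S}|\le n^2$ and we let $E$ be as in \ref{sk4}. In both cases,
$\dim E\le Cm\Lambda\ln n\le C\Delta\ln n$. Hence
$$\dim(E+E')\le Ck\Delta\ln n
=Ck\,(12\beta^2)^{4/k}\,\theta^{-4/k}\,n^{1/k}(\ln n)^{1+2/k}.$$
The factor $(12\beta^2)^{4/k}$ is bounded independently of $k$. By \ref{li3} and \ref{ra1},
it thus remains only to show that $E$ $(\beta+\theta)$-separates $u$ and $v$ for each
$\{u,v\}\in{\mathcal P}$.

Let $\{u,v\}\in{\mathcal P}$, let $t=t_{uv}$ and let $h=h_{u,t}-h_{v,t}$. By \ref{sk4}, there exists
$f\in E$ such that $\Lip(f-h)\le2\varepsilon$. By \ref{li5} and the inequality $\beta\ge2$, we have
$$\Lip(f)\le1+2\varepsilon\le1+\beta\varepsilon$$
and
$$f(u)-f(v)\ge2t-2\varepsilon d(u,v)=(1-6\varepsilon-2\beta\varepsilon)\frac{d(u,v)}\beta
\ge(1-5\beta\varepsilon)\frac{d(u,v)}\beta.$$
Since $\beta\varepsilon\le1/10$, we also have
$$\beta\,\frac{1+\beta\varepsilon}{1-5\beta\varepsilon}\le\beta(1+12\beta\varepsilon)=\beta+\theta.$$
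The function $f/(1+\beta\varepsilon)$ therefore satisfies the conditions in \ref{li2} with
$\alpha=\beta+\theta$.
\end{proof}

\begin{corollary}\label{exp}
For each fixed $\alpha>2$, we have $D_n(\alpha)\le n^{1/\lceil\alpha/2\rceil+o(1)}$ as $n\to\infty$.
\end{corollary}

\begin{proof}
Let $k=\lceil\alpha/2\rceil$. Then $k\ge2$ and $\alpha>2k-2$. We apply \ref{main} with
$\theta=\min\{1,\ \alpha-2k+2\}$.
\end{proof}

\begin{corollary}\label{sep}
Let $k\in\{2,3,4,6\}$ and let $2k-2<\alpha<2k-1$. Then
$$\frac{U_n(\alpha)}{D_n(\alpha)}\ge n^{1/(k^2-k)-o(1)}$$
as $n\to\infty$.
\end{corollary}

\begin{proof}
It is shown in \cite{mat} (see also \cite[\S15.3]{book}) that if $j\in\{1,2,3,5\}$ and
$\alpha<2j+1$, then $U_n(\alpha)\ge c(\alpha)n^{1/j}$ for some $c(\alpha)>0$. We apply this with
$j=k-1$ and compare with \ref{exp}.
\end{proof}

\begin{remark}\label{girth}
The lower bound quoted in the proof of \ref{sep} needs only graphs with $n$ vertices, girth greater
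than $2j$ and at least a constant times $n^{1+1/j}$ edges. Erd\H os conjectured that such graphs
exist for every $j$. If they do, then \ref{sep} holds for every $k\ge2$. In any case, \ref{sep} shows
that the normed space in \ref{main} cannot, in general, be chosen independently of the metric space.
\end{remark}

\begin{remark}\label{open}
We have not determined the order of growth of $D_n(\alpha)$ in general. For $2k-1\le\alpha\le2k$,
the exponent in \ref{exp} is the same as the exponent in \eqref{old}, and as $\alpha\to\infty$, both
are asymptotic to $2/\alpha$. We do not know whether the constant $2$ can be lowered.
\end{remark}

\end{document}
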